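\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[a4paper, margin=2.7cm]{geometry}

\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cv}{cv}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Rd}{Rd}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\rnd}{rnd}

\newcommand{\Mwf}{\mathcal{M}}
\newcommand{\Nwf}{\mathcal{N}}
\newcommand{\Xwf}{\mathcal{X}}
\newcommand{\bfrak}{\mathfrak{b}}
\newcommand{\cfrak}{\mathfrak{c}}
\newcommand{\dfrak}{\mathfrak{d}}
\newcommand{\Dor}{\mathbb{D}}
\newcommand{\Kor}{\mathbb{K}}
\newcommand{\Por}{\mathbb{P}}
\newcommand{\Qor}{\mathbb{Q}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\kb}{\kappa_{b}}
\newcommand{\kd}{\kappa_{d}}
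\newcommand{\kcm}{\kappa_{cm}}
\newcommand{\kcn}{\kappa_{cn}}
\newcommand{\knm}{\kappa_{nm}}
\newcommand{\knn}{\kappa_{nn}}
\newcommand{\kct}{\kappa_{ct}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{context}[theorem]{Context}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\title{Cicho\'n's diagram is not self-dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We force $\dfrak<\cov(\Nwf)<\non(\Mwf)<\non(\Nwf)$ with a ccc poset, although the dual chain of inequalities is refutable in ZFC. This constellation implies $\non(\Mwf)\geq\aleph_{\omega_1}$, and the bound is attained. With $\non(\Mwf)$ regular it has large cardinal strength, and it can be forced from a failure of the singular cardinal hypothesis at uncountable cofinality.
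\end{abstract}

\maketitle

\section{Introduction}

Suppose that the cardinal characteristics of measure and category can consistently be arranged in a certain order. Is the mirror image of this order consistent as well? Can the order be realized with small cardinals? Can it at least be realized with regular ones? We exhibit an order for which the first two answers are negative, and for which a positive answer to the third needs large cardinals.

Let $\Nwf$ and $\Mwf$ be the ideals of null and of meager sets of reals. We write $\add$, $\cov$, $\non$ and $\cof$ for the additivity, covering number, uniformity and cofinality of an ideal, $\bfrak$ and $\dfrak$ for the unbounding and dominating numbers, and $\cfrak$ for $2^{\aleph_0}$. These cardinals form Cicho\'n's diagram, where an arrow stands for $\leq$ (see \cite{BJ}):
\[
\begin{array}{ccccccccccc}
&&\cov(\Nwf)&\to&\non(\Mwf)&\to&\cof(\Mwf)&\to&\cof(\Nwf)&\to&\cfrak\\
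&&&&\uparrow&&\uparrow\\
&&\big\uparrow&&\bfrak&\to&\dfrak&&\big\uparrow\\
&&&&\uparrow&&\uparrow\\
\aleph_1&\to&\add(\Nwf)&\to&\add(\Mwf)&\to&\cov(\Mwf)&\to&\non(\Nwf)
\end{array}
\]
Two entries are determined by the others: $\add(\Mwf)=\min\{\bfrak,\cov(\Mwf)\}$ and $\cof(\Mwf)=\max\{\dfrak,\non(\Mwf)\}$. The \emph{dual} of a chain of inequalities is obtained by turning the diagram by a half turn and reversing the inequalities. This exchanges $\add$ with $\cof$, $\cov$ with $\non$, $\bfrak$ with $\dfrak$, and $\aleph_1$ with $\cfrak$.

For constellations with two values, consistency is invariant under duality \cite{BJS}. Goldstern, Mej\'ia and Shelah \cite{GMS} separated the entries of the left side. Their construction led to models with ten different values \cite{GKS,KST,GKMS}, in two orders. Both orders are self-dual and satisfy $\non(\Mwf)<\cov(\Mwf)$. Less is known when $\cov(\Mwf)<\non(\Mwf)$; see \cite[Question~3]{GKMS}. Creature forcing gives $\aleph_1=\dfrak=\cov(\Nwf)<\non(\Mwf)<\non(\Nwf)$ \cite{FGKS}, and Brendle's shattered iterations give $\aleph_1<\cov(\Mwf)=\non(\Nwf)<\cov(\Nwf)=\non(\Mwf)$ \cite{Br}.

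This paper is about the constellation
\begin{equation}\tag{$*$}
\dfrak<\cov(\Nwf)\leq\non(\Mwf)<\non(\Nwf).
\end{equation}
We prove the following.
\begin{itemize}
\item \emph{Duality fails.} The dual of $(*)$, namely $\cov(\Nwf)<\cov(\Mwf)\leq\non(\Nwf)<\bfrak$, is refutable. But $(*)$ is consistent relative to ZFC. Indeed, so is
\[\aleph_1=\add(\Nwf)<\bfrak<\cov(\Mwf)<\dfrak<\cov(\Nwf)<\non(\Mwf)<\non(\Nwf)<\cof(\Nwf)=\cfrak,\]
and so is the same chain with $\bfrak$ and $\cov(\Mwf)$ exchanged.
\item \emph{The order forces the continuum to be large.} $(*)$ implies $\non(\Mwf)\geq\aleph_{\omega_1}$, and it is consistent with $\non(\Mwf)=\aleph_{\omega_1}$ and $\cfrak=\aleph_{\omega_1+1}$.
\item \emph{Regular values need large cardinals.} If $(*)$ holds and $\non(\Mwf)$ is regular, then there is an inner model with a measurable cardinal. Relative to a supercompact cardinal, both chains above are consistent with all values regular.
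\item \emph{There is an exact criterion.} If $\lambda^{\aleph_0}=\lambda$ is infinite, then some ccc poset forces $(*)$ with $\non(\Mwf)=\lambda$ if and only if $\cof([\lambda]^{\leq\chi})>\lambda$ for some infinite $\chi<\lambda$.
\end{itemize}

The ZFC halves of these statements are short consequences of known facts about closed null sets, and we prove them in Section~\ref{SecZFC}. The substance of the paper is the forcing construction behind Main Theorem~\ref{MainThm}. In our models $\add(\Nwf)=\aleph_1$ and $\cof(\Nwf)=\cfrak$, so they have eight different values and not ten.

The closest earlier method is that of \cite{Br}. From there we take the idea of starting with many independent random reals and adding further reals, each of which depends on only some of them. We also use Hechler's nonlinear iteration \cite{He} and, as in creature forcing, parameters that grow fast enough for each level to absorb all possibilities below it.

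\section{Informal overview}\label{SecOverview}

\subsection{The obstacle}
Every null set is a union of $\dfrak$ many $F_\sigma$ null sets, and there is a family $F$ of $\non(\Mwf)$ many null sets such that every $F_\sigma$ null set lies inside a member of $F$. Assume $\dfrak<\cov(\Nwf)$. For any $\dfrak$ many members of $F$ we can choose a real outside all of them, and the reals chosen in this way form a non-null set. So $\non(\Nwf)\leq\cof([F]^{\leq\dfrak})$. For most values of $|F|$ this refutes $(*)$. It leaves room only when the cofinality exceeds $|F|$, as it does for a singular cardinal $\mu=\sup_{i<\theta}\mu_i$ with $\theta=\dfrak$.

We therefore want a model in which this estimate is sharp. We index random reals by sets $r\subseteq\mu$ of size less than the intended $\cov(\Nwf)$. For each such set $y$ we add a null set that covers the random reals with $y\not\subseteq r$. The witnesses for $\non(\Mwf)$ are indexed only by \emph{bounded} sets $y$, so there are few of them. The $i$-th dominating real must know how the null set for $y$ covers the real for $r$ when $y\cap\mu_i\not\subseteq r$, and must not know this otherwise.

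\subsection{A generic measure}
These requirements are circular. The null sets have to cover reals computed from the dominating family, and the dominating family has to dominate reals computed from the null sets. We do not add these objects by an iteration. Instead, an auxiliary poset $\Qor$ adds a probability measure that describes all of them at once. The actual forcing $\Por$ consists of the ground model Baire sets, modulo those that $\Qor$ forces to be null. Although $\Qor$ collapses cardinals, $\Por$ is ccc.

The measure is given by a \emph{schedule}. At each level $n<\omega$, the schedule may instruct one of our objects to compute its $n$-th value from finitely many random inputs. Restrictions on the inputs ensure that the random reals stay random where they should.

\subsection{Holes}
Each instruction carries a label $i<\theta$. A dominating real of stage $i$ sees only the instructions with smaller labels, and the other levels appear to it as holes. Main Lemma~\ref{MainLemma} says that Borel functions can be approximated uniformly over all ways of filling the holes. So the dominating real does its job no matter what is put into the holes later. On the other hand, what is put there is generic over that dominating real, and so it can be used for covering. This resolves the circularity.

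\section{Background, and what ZFC proves}\label{SecZFC}

Two functions in $\omega^\omega$ are \emph{infinitely equal} if they agree at infinitely many places. A \emph{slalom of width $h$} is a function $\psi$ with $\psi(n)\in[\omega]^{\leq h(n)}$ for all $n$. It \emph{localizes} $f$ if $f(n)\in\psi(n)$ for almost all $n$, and it \emph{catches} $f$ if this holds for infinitely many $n$. Cofinalities of families of sets refer to inclusion.

\begin{fact}[{\cite[2.3.9, 2.4.1 and 2.4.7]{BJ}}]\label{FactChar}\
\begin{enumerate}[(a)]
\item $\cov(\Mwf)$ is the least size of an $F\subseteq\omega^\omega$ such that no function is infinitely equal to all members of $F$, and $\non(\Mwf)$ is the least size of an $F\subseteq\omega^\omega$ such that every function is infinitely equal to some member of $F$.
\item $\add(\Nwf)$ is the least size of an $F\subseteq\omega^\omega$ that is not localized by a single slalom of width $n+1$, and $\cof(\Nwf)$ is the least number of such slaloms needed to localize all functions.
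\end{enumerate}
\end{fact}

\begin{remark}\label{RemCatch}
Catching by slaloms of a fixed width $h\geq1$ is as good as infinite equality. Split $\omega$ into intervals $I_n$ of length $h(n)$ and let $\hat f(n)$ code $f\rest I_n$. Given $\psi$, let $\hat\psi$ agree at the $l$-th point of $I_n$ with the function coded by the $l$-th element of $\psi(n)$. If $\psi$ catches $\hat f$, then $\hat\psi$ and $f$ are infinitely equal.
\end{remark}

Let $\langle O^n_l: l<\omega\rangle$ list the clopen subsets of $2^\omega$ of measure at most $2^{-n}$. For $f\in\omega^\omega$, let $N_f$ be the set of points that lie in $O^n_{f(n)}$ for infinitely many $n$. The sets $N_f$ form a base of $\Nwf$.

Let $\cv(\lambda,\chi,\sigma)$ be the least size of a family $\mathcal{P}\subseteq[\lambda]^{\leq\chi}$ such that every set in $[\lambda]^{\leq\chi}$ is covered by fewer than $\sigma$ members of $\mathcal{P}$. This is Shelah's covering number $\cov(\lambda,\chi^+,\chi^+,\sigma)$ \cite{Sh}. The next proof combines two observations found in \cite[Theorem~1.1(3) and Lemma~4.1]{BS}, the first of which is due to Miller.

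\begin{theorem}\label{ThmZFC}\
\begin{enumerate}[(a)]
\item $\cov(\Nwf)<\cov(\Mwf)\leq\non(\Nwf)<\bfrak$ is impossible.
\item If $\dfrak<\cov(\Nwf)$, then $\non(\Nwf)\leq\cv(\non(\Mwf),\dfrak,\bfrak)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $x\in N_c$ let $t_{c,x}(n)$ be the least $m>n$ with $x\in O^m_{c(m)}$. For $g\in\omega^\omega$ choose $c*g\in\omega^\omega$ with $O^n_{(c*g)(n)}=\bigcup_{n<m\leq g(n)}O^m_{c(m)}$. Then:
\begin{equation}\label{EqStar}
\text{if $t_{c,x}\leq^*g$ and $f$ is infinitely equal to $c*g$, then $x\in N_f$.}
\end{equation}

(a) Assume the inequalities. Take a non-null set $Y$ of size $\non(\Nwf)$ and a set $C$ of size $\cov(\Nwf)$ with $\bigcup_{c\in C}N_c=2^\omega$. Some $g$ dominates all $t_{c,x}$ with $c\in C$ and $x\in Y\cap N_c$, and some $f$ is infinitely equal to $c*g$ for all $c\in C$. By \eqref{EqStar}, $Y\subseteq N_f$, a contradiction.

(b) Let $F$ witness $\non(\Mwf)$ as in Fact~\ref{FactChar}, and let $\mathcal{P}\subseteq[F]^{\leq\dfrak}$ witness $\cv(|F|,\dfrak,\bfrak)$. For $p\in\mathcal{P}$ choose $x_p\notin\bigcup_{f\in p}N_f$. Suppose that all the $x_p$ lie in one set $N_c$. For each $g$ in a dominating family $D$ of size $\dfrak$, choose $f_g\in F$ infinitely equal to $c*g$. Fewer than $\bfrak$ of the sets $D_p=\{g\in D: f_g\in p\}$ cover $D$, so some $D_p$ is dominating. Take $g\in D_p$ with $t_{c,x_p}\leq^*g$. Then $x_p\in N_{f_g}$ by \eqref{EqStar}, a contradiction.
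\end{proof}

\begin{corollary}\label{CorZFC}
Assume $(*)$ and put $\lambda=\non(\Mwf)$.
\begin{enumerate}[(a)]
\item $\cof([\lambda]^{\leq\dfrak})>\lambda$, and $\lambda\geq\dfrak^{+\bfrak}\geq\aleph_{\omega_1}$.
\item If $\lambda$ is regular, there is an inner model with a measurable cardinal.
\item If the universe is a ccc extension of a model of GCH, then $\bfrak\leq\cf(\lambda)\leq\dfrak$ and $\non(\Nwf)=\lambda^+$.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $\cv(\kappa)$ for $\cv(\kappa,\dfrak,\bfrak)$. By Theorem~\ref{ThmZFC}, $\lambda<\non(\Nwf)\leq\cv(\lambda)\leq\cof([\lambda]^{\leq\dfrak})$. If $\kappa>\dfrak$ has cofinality $<\bfrak$ or $>\dfrak$, then a union of witnesses for the ordinals $\alpha<\kappa$ is a witness for $\kappa$, so
\begin{equation}\label{EqCv}
\cv(\kappa)\leq\kappa\cdot\sup\nolimits_{\alpha<\kappa}\cv(|\alpha|).
\end{equation}
By induction, $\cv(\kappa)\leq\kappa$ for all infinite $\kappa<\dfrak^{+\bfrak}$, which gives (a). In the situation of (c), sets of size $\dfrak$ are covered by ground model sets of the same size, so $\cv(\kappa)\leq\kappa^+$ for all infinite $\kappa$. Together with \eqref{EqCv}, this gives (c).

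If there is no inner model with a measurable cardinal, then every uncountable set of ordinals is covered by a set of the same size from the Dodd--Jensen core model, which satisfies GCH \cite{DJ}. That model has only $\lambda$ bounded subsets of $\lambda$. So $\cof([\lambda]^{\leq\dfrak})=\lambda$ for regular $\lambda>\dfrak$, and (b) follows from (a).
\end{proof}

\section{Schedules and the generic measure}\label{SecSchedules}

By recursion on $n<\omega$ define the following numbers and finite sets:
\begin{gather*}
h_n=\Bigl(\prod_{m<n}|\Omega_m|\Bigr)^n,\qquad G_n=2^nh_n,\qquad \Sigma_n=[G_n]^{\leq h_n},\\
L_n=2^n(n+1)\prod_{m\leq n}|\Sigma_m|,\qquad U_n=\prod_{m<n}L_m,\qquad \Omega_n=L_n\times 2^{U_n}.
\end{gather*}
Here $U_n$ is a set of sequences, the $n$-th level of a tree. A point $\langle(j_n,\rho_n):n<\omega\rangle$ of $\prod_n\Omega_n$ consists of a branch $j$ of this tree and a $2$-coloring of its nodes. Let $\br$ map this point to $j$, and let $\rnd$ map it to the sequence $\langle\rho_n(j\rest n):n<\omega\rangle\in2^\omega$ of colors along the branch.

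\begin{context}\label{Frame}
Until the end of Section~\ref{SecReals}, fix uncountable regular cardinals $\kb\leq\theta\leq\kd$ and pairwise disjoint infinite sets $R$, $X$, $C$, $A$. The members of $S=R\cup X$ are called \emph{sources}, those of $C$ \emph{covers}, those of $A$ \emph{guessers}, and those of $I=S\cup C\cup A$ \emph{variables}. Fix also
\begin{enumerate}[(i)]
\item for each $c\in C$, a $\subseteq$-increasing sequence $\langle\Rd_i(c):i<\theta\rangle$ of subsets of $R$, with union $\Rd(c)$ (the sources that $c$ may read freely at stage $i$), and
\item for each $a\in A$, a \emph{stage} $\st(a)<\theta$ and a set $\Rd(a)\subseteq S$.
\end{enumerate}
\end{context}

Sources in $R$ will give random reals and sources in $X$ eventually different reals. Covers will give null sets, and guessers infinitely equal reals.

The \emph{alphabet} $Z_{v,n}$ of a variable $v$ at \emph{level} $n$ is $\Omega_n$ for a source, $\Sigma_n$ for a cover, and $[\omega]^{\leq h_n}$ for a guesser. For $W\subseteq I$ let $\Xwf_W=\prod_{v\in W,\,n<\omega}Z_{v,n}$, and put $\Omega=\Xwf_S$. We write $x(v)$ for $\langle x(v,n):n<\omega\rangle$. A function on $\Omega$ that depends on finitely many coordinates is identified with its finite table, so it has the same meaning in all models.

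\begin{definition}\label{DefSchedule}
A \emph{schedule} is a sequence $k$ of length $|k|\leq\omega$. Each entry $k(n)$ is a \emph{hole}, or an \emph{idle entry} with a \emph{label} $i<\theta$, or an \emph{instruction} $(i,v,\tau,n^*)$. An instruction consists of a label $i<\theta$, an \emph{owner} $v\in C\cup A$, a function $\tau:\Omega\to Z_{v,n}$ and a number $n^*$ with $n\leq n^*<|k|$. If $v\in C$, we call $\tau$ the \emph{cover function at level $n$}, and we say that it is \emph{safe for} $r\in R$ if it does not depend on the coordinate $(r,n)$. Every instruction has to satisfy the following.
\begin{enumerate}[(S1)]
\item $\tau$ depends on finitely many coordinates, all at levels in $[n,n^*]$. No entry in $[n,n^*]$ is a hole, and all of them have labels $\leq i$.
\item If $v\in C$, then $\tau$ is safe for all $r\in R\smallsetminus\Rd_i(v)$.
\item If $v\in A$, then $i=\st(v)$, and $\tau$ is a function of the coordinates in $\Rd(v)\times[n,n^*]$ and of the values of those cover functions at levels in $(n,n^*]$ that are safe for all $r\in R\smallsetminus\Rd(v)$.
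\end{enumerate}
For $i<\theta$, let $k^i$ be obtained from $k$ by turning all entries with labels $\geq i$ into holes.
\end{definition}

By (S1), $k^i$ is a schedule. If $n$ is a hole of a schedule $k$, then $k\rest n$ is a schedule, and no instruction of $k$ depends on a coordinate at level $n$. The requirements on an instruction never mention lower levels. So we may \emph{splice}: if $k$ and $k'$ are schedules and $|k|\leq|k'|$, then overwriting the first $|k|$ entries of $k'$ by $k$ gives a schedule.

Let $\Kor$ be the poset of finite schedules under end-extension, and let $\Kor^i=\{k\in\Kor:k=k^i\}$. A generic filter for $\Kor$ is given by an infinite schedule $K$. By splicing, $k\mapsto k^i$ is a projection onto $\Kor^i$, from $\Kor$ and from each $\Kor^j$ with $j\geq i$. So $K^i$ is $\Kor^i$-generic, and the quotients are
\[\Kor/K^i=\{k\in\Kor:k^i\subseteq K^i\}\quad\text{and}\quad\Kor^j/K^i=\{k\in\Kor^j:k^i\subseteq K^i\}.\]

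\begin{definition}
The conditions of $\Tor$ are the pairs $(m,t)$, where $m<\omega$ and $t$ assigns to each of finitely many variables $v$ a \emph{stem} $t(v)\in\bigcup_l\prod_{n<l}Z_{v,n}$. We let $(m',t')\leq(m,t)$ if $m'\geq m$, $t'\supseteq t$, and all new stems have length at least $m$.
\end{definition}

A generic filter for $\Tor$ is given by a function $T$ that assigns a stem to every variable. Say that $v$ is \emph{awake} at level $n$ if $|T(v)|\leq n$. Only finitely many variables are awake at each level. In particular, $I$ is countable in $V[T]$.

\begin{fact}\label{FactChange}
In $\Kor$, and in each of the quotients above, splicing gives an isomorphism between the cones below two conditions of the same length. In $\Tor$, the cones below $(m,t)$ and $(m,t')$ are isomorphic when $\dom t=\dom t'$. So replacing one such initial part of a generic object by the other gives a generic object with the same extension.
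\end{fact}

Given $T$ and an infinite schedule $K$, let $P$ be the uniform product measure on $\Omega_T=\{w\in\Omega: T(s)\subseteq w(s)\text{ for all }s\in S\}$. Define $\Phi:\Omega\to\Xwf_I$ by $\Phi(w)(s)=w(s)$ for $s\in S$ and, for $v\in C\cup A$,
\[
\Phi(w)(v,n)=\begin{cases}
T(v)(n)&\text{if $n<|T(v)|$,}\\
\tau(w)&\text{if $v$ is awake at $n$ and $K(n)$ is an instruction $(i,v,\tau,n^*)$,}\\
\emptyset&\text{otherwise.}
\end{cases}
\]

Next we add the dominating reals. Let $B=\kb\times\kd\times\theta$, where $b'<b$ means that $b'$ is strictly smaller in all three coordinates. Let $i(b)$ be the last coordinate of $b$.

\begin{definition}
Work in $V[T,K]$. By recursion we define posets $\Dor_D$ for downward closed $D\subseteq B$ from $V$, and we write $\Dor_{<b}$ when $D=\{b':b'<b\}$. A condition is a finite partial function $q$ on $D$ with values $q(b)=(\sigma,F)$. Here $\sigma\in\omega^{<\omega}$ is the \emph{stem}, and $F$ is a finite set of nice $\Dor_{<b}$-names for members of $\omega^\omega$, \emph{all of which belong to} $V[T,K^{i(b)}]$. We let $q'\leq q$ if, whenever $q(b)=(\sigma,F)$, we have $q'(b)=(\sigma',F')$ with $\sigma\subseteq\sigma'$ and $F\subseteq F'$, and the part of $q'$ below $b$ forces $\dot f(n)\leq\sigma'(n)$ for all $\dot f\in F$ and $|\sigma|\leq n<|\sigma'|$. Put $\Dor=\Dor_B$.
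\end{definition}

Let $H$ be $\Dor$-generic, let $H_D=H\cap\Dor_D$, and let $g_b$ be the union of the stems at $b$. Put $M_b=V[T,K^{i(b)}][H_{<b}]$.

\begin{fact}\label{FactHechler}\
\begin{enumerate}[(a)]
\item $\Dor_D$ is a complete subposet of $\Dor$. If $i(b)\leq i$ for all $b\in D$, then $\Dor_D\in V[T,K^i]$.
\item $\Dor$ depends only on the sequence of models $V[T,K^i]$. Finitely many conditions whose stems agree at common coordinates have a common extension.
\item If $b'>b$, then $g_{b'}$ dominates all functions in $M_b$. If $b'\not<b$, then no function in $M_b$ dominates $g_{b'}$.
\end{enumerate}
\end{fact}

\begin{proof}
If $q\in\Dor$ and $q'\leq q\rest D$ in $\Dor_D$, then $q'\cup q\rest(B\smallsetminus D)$ extends both. The rest of (a) and (b) can be read off from the definition. A density argument shows that $g_{b'}$ dominates $M_{b'}$, which contains $M_b$ when $b'>b$. If $b'\not<b$, then $b'$ is not in $D=\{b'':b''<b\text{ or }b''<b'\}$. In $\Dor_{D\cup\{b'\}}$ the stem at $b'$ can always be extended by an arbitrarily large value, so $g_{b'}$ is unbounded over $V[T,K][H_D]\supseteq M_b$.
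\end{proof}

\begin{definition}\label{DefP}
Let $\Qor=(\Tor\times\Kor)*\dot\Dor$ and $\Xwf=\Xwf_I\times(\omega^\omega)^B$. In the $\Qor$-extension, let $\nu$ be the distribution of the point $(\Phi(w),\langle g_b:b\in B\rangle)$ when $w$ is chosen according to $P$.

In $V$, a \emph{Baire set} or \emph{Baire function} on $\Xwf$ is a Borel set or function of countably many coordinates. In extensions it is interpreted through its code. Let $\mathcal{J}$ be the set of Baire sets $E\in V$ such that $\Qor$ forces $\nu(E)=0$. This is a proper $\sigma$-ideal. Let $\Por$ be the poset of Baire sets not in $\mathcal{J}$, ordered by inclusion modulo $\mathcal{J}$.
\end{definition}

\section{The chain condition}\label{SecCcc}

\begin{lemma}\label{LemCcc}
$\Por$ is ccc.
\end{lemma}

\begin{proof}
Let $E_\alpha\in\Por$ for $\alpha<\omega_1$. Choose rationals $\varepsilon_\alpha>0$ and conditions $((m_\alpha,t_\alpha),k_\alpha,\dot q_\alpha)\in\Qor$ forcing $\nu(E_\alpha)>\varepsilon_\alpha$. By extending the first two components we arrange, in this order, that
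\begin{itemize}
\item they decide the finite function $\sigma_\alpha$ that lists the stems of $\dot q_\alpha$,
\item $\dom t_\alpha$ contains all sources on which an instruction of $k_\alpha$ depends, and
\item $|k_\alpha|=m_\alpha$, and all stems in $t_\alpha$ have length at most $m_\alpha$.
\end{itemize}
For $v\in\dom t_\alpha$, the sequence $\Phi(w)(v)\rest m_\alpha$ is then computed by $t_\alpha$ and $k_\alpha$ from the restriction of $w$ to the finite set $(S\cap\dom t_\alpha)\times m_\alpha$. So it ranges over a finite set $Y_{\alpha,v}\in V$.

After thinning out, the numbers $m_\alpha$, $\varepsilon_\alpha$ and $\prod_v|Y_{\alpha,v}|$ have constant values $m$, $\varepsilon$ and $d$, the sets $\dom t_\alpha$ and the sets $\dom\sigma_\alpha$ form $\Delta$-systems, and on the roots $Y_{\alpha,v}$ and $\sigma_\alpha(b)$ do not depend on $\alpha$. Keep a finite number $l>d/\varepsilon$ of the indices, say $\alpha<l$. Let $F=\bigcup_{\alpha<l}\dom t_\alpha$ and $Y=\prod_{v\in F}Y_v$, where $Y_v=Y_{\alpha,v}$ for any $\alpha$ with $v\in\dom t_\alpha$.

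Take $(T,K)$ generic below $((m,\zeta_0),k_0)$ for some $\zeta_0\in Y$. For $\zeta\in Y$ and $\alpha<l$, let $T_\zeta$ be $T$ overwritten by $\zeta$, let $T_{\alpha,\zeta}$ be $T_\zeta$ overwritten by $t_\alpha$, and let $K_\alpha$ be $K$ overwritten by $k_\alpha$. By Fact~\ref{FactChange}, the pairs $(T_\zeta,K)$ and $(T_{\alpha,\zeta},K_\alpha)$ are generic, the latter below $((m,t_\alpha),k_\alpha)$. They are finite modifications of each other, so they all give the same models $V[T,K^i]$ and the same poset $\Dor$. Let $q_{\alpha,\zeta}\in\Dor$ be the value of $\dot q_\alpha$ under $(T_{\alpha,\zeta},K_\alpha)$. By Fact~\ref{FactHechler}(b), there is a generic $H\subseteq\Dor$ that contains all the $q_{\alpha,\zeta}$.

In $V[T,K,H]$, let $\nu_\zeta$ and $\nu_{\alpha,\zeta}$ be the measures given by the $\Qor$-generic triples $(T_\zeta,K,H)$ and $(T_{\alpha,\zeta},K_\alpha,H)$. We have $\nu_{\alpha,\zeta}(E_\alpha)>\varepsilon$. In the definition of $\nu_{\alpha,\zeta}$, condition on the restriction of $w$ to $(S\cap\dom t_\alpha)\times m$. This makes all values below level $m$ constant and changes nothing at the levels $\geq m$. Hence $\nu_{\alpha,\zeta}$ is a convex combination of the $d$ measures $\nu_{\zeta'}$ for which $\zeta'\in Y$ agrees with $\zeta$ outside $\dom t_\alpha$. At least one of them gives $E_\alpha$ measure $>\varepsilon$.

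As this holds for every $\zeta$, the average $\bar\nu$ of all the $\nu_\zeta$ satisfies $\bar\nu(E_\alpha)>\varepsilon/d>1/l$ for each $\alpha<l$. So there are $\alpha<\beta<l$ and $\zeta\in Y$ with $\nu_\zeta(E_\alpha\cap E_\beta)>0$. Thus $E_\alpha\cap E_\beta\notin\mathcal{J}$.
\end{proof}

The following consequences are standard (compare \cite[Chapter~2]{Za}). Since $\mathcal{J}$ is a $\sigma$-ideal, a generic filter for $\Por$ determines a point of $\Xwf$, which lies in exactly those ground model Baire sets that belong to the filter. By the ccc, a name for an integer is given by a countable partition of $\Xwf$ into Baire sets. So we obtain:

\begin{fact}\label{FactTransfer}
Every $\Por$-name for a real is forced to be the value of a ground model Baire function at the generic point. If $\Qor$ forces that a ground model Baire property holds $\nu$-almost surely, then $\Por$ forces that the generic point has this property.
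\end{fact}

\section{Properties of the generic measure}\label{SecReals}

In this section we work in a $\Qor$-extension $V[T,K,H]$. We write $x=\Phi(w)$, and ``almost surely'' refers to $P$. Throughout, $W$ is a subset of $I$ that belongs to $V$ and is countable there.

\subsection{Evading}

\begin{lemma}\label{LemEvade}
Let $s\in X\smallsetminus W$, and let $\psi$ be a Borel function from $\Xwf_W$ to the slaloms of width $n+1$. Almost surely, $\psi(x\rest W)$ does not localize $\br(x(s))$. If moreover $s\notin\Rd(a)$ for all $a\in W\cap A$, then almost surely $\psi(x\rest W)$ does not catch $\br(x(s))$.
\end{lemma}

\begin{proof}
Write $j=\br(x(s))$ and consider only levels $n$ at which $s$ is awake, so that $j_n$ is uniformly distributed in $L_n$. By genericity $K$ has infinitely many holes. If $n$ is a hole, then $x\rest W$ does not depend on $w(s,n)$, so $j_n\in\psi(x\rest W)(n)$ has probability at most $(n+1)/L_n\leq2^{-n}$. This proves the first statement.

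For the second, fix the values of all sources except $s$. Let $Y_m\in\Sigma_m$ be the value of the cover function at level $m$, or $\emptyset$ if there is none. By (S3), $x\rest W$ is a continuous function of $\langle Y_m:m<\omega\rangle$. By (S1), $\langle Y_m:m>n\rangle$ is independent of $j_n$. Summing over the possible values of $\langle Y_m:m\leq n\rangle$, we see that $j_n\in\psi(x\rest W)(n)$ has probability at most $(n+1)\prod_{m\leq n}|\Sigma_m|/L_n=2^{-n}$. Now apply the Borel--Cantelli lemma.
\end{proof}

A cover function at level $n$ that is safe for $r$ may still read all of $w(r)$ above level $n$. It learns little about $\rnd(w(r))$, because it does not know where the branch goes at level $n$. To make this precise we use the mutual information $\mathrm{I}(\cdot\,;\cdot)$ of finite random variables, with logarithms to base $2$ (see \cite[Chapter~2]{CT}). By the chain rule, $\sum_l\mathrm{I}(Q_l;Y)\leq\mathrm{I}(\langle Q_l\rangle_l;Y)$ whenever the $Q_l$ are independent.

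\begin{lemma}\label{LemRandom}
Let $r\in R\smallsetminus W$, and assume $r\notin\Rd(v)$ for all $v\in W\cap(C\cup A)$. For every Borel $z:\Xwf_W\to\omega^\omega$, almost surely $\rnd(x(r))\notin N_{z(x\rest W)}$.
\end{lemma}

\begin{proof}
Fix the values of all sources except $r$. The stem of $r$ only conditions on an event of positive probability, so we may assume that $w(r)=\langle(j_n,\rho_n):n<\omega\rangle$ is uniformly distributed. Let $Y_n\in\Sigma_n$ be the value of the cover function at level $n$ if there is one and it is safe for $r$, and let $Y_n=\emptyset$ otherwise. Then $Y_n$ depends only on the levels $>n$ of $w(r)$. By (S2) and (S3), $x\rest W$ is a continuous function of $Y=\langle Y_n:n<\omega\rangle$. By Fubini's theorem, it suffices to show that the joint distribution of $\rnd(w(r))$ and $Y$ is absolutely continuous with respect to the product of their distributions.

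Fix $e<\omega$. For $n\leq e$ and $u\in U_n$ put
\[Q^u=\bigl\langle\rho_m(u^\frown j\rest[n,m)):n\leq m<e\bigr\rangle,\qquad Q_n=\langle Q^u:u\in U_n\rangle,\qquad\bar Y_n=Y\rest[n,e).\]
So $Q_0$ is $\rnd(w(r))\rest e$, and $Q_e$ is constant. The array $Q_n$ depends only on the levels $\geq n$. It is uniformly distributed, since for fixed $j$ its entries are the colors of distinct nodes. For $n<e$, split $Q_{n+1}$ into the independent parts $Q_{n+1,l}=\langle Q^{u^\frown l}:u\in U_n\rangle$, where $l<L_n$. The array $Q_n$ is determined by $\rho_n$ and $Q_{n+1,j_n}$, and $(j_n,\rho_n)$ is independent of $(Q_{n+1},\bar Y_n)$. Hence $J_n=\mathrm{I}(Q_n;\bar Y_n)$ satisfies
\[J_n\leq\frac1{L_n}\sum_{l<L_n}\mathrm{I}(Q_{n+1,l};\bar Y_n)\leq\frac{\mathrm{I}(Q_{n+1};\bar Y_n)}{L_n}\leq\frac{J_{n+1}+\log|\Sigma_n|}{L_n}.\]
Since $J_e=0$ and $L_n\geq1+\log|\Sigma_n|$, downward induction gives $J_0\leq1$.

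Let $f_e$ be the density of the joint distribution with respect to the product distribution, both restricted to the first $e$ coordinates. Under the product distribution the $f_e$ form a martingale, and we have just shown that $\int f_e\log f_e\leq1$. So this martingale is uniformly integrable, and its limit is a density for the joint distribution.
\end{proof}

\subsection{Dominating}

\begin{context}\label{CtxStage}
Say that $W$ is \emph{settled at} $i<\theta$ if $\st(a)<i$ for all $a\in W\cap A$, and $\Rd(c)\cap W\subseteq\Rd_i(c)$ for all $c\in W\cap C$. Since $\theta$ is regular and uncountable in $V$, this holds for all large $i$. Fix such an $i$, and a downward closed $D\subseteq B$ from $V$ with $i(b)\leq i$ for all $b\in D$. Put
\[M=V[T,K^i][H_D]\qquad\text{and}\qquad\Kor^+=\Kor^{i+1}/K^i.\]
By Fact~\ref{FactHechler}(a) and the product lemma, $K$ is $\Kor/K^i$-generic over $M$, and $K^{i+1}$ is $\Kor^+$-generic over $M$.
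\end{context}

\begin{definition}
Let $K'$ be $\Kor^+$-generic over $M$. A \emph{filling} of $K'$ is a function $\varphi$ that assigns to some holes $n$ of $K'$ a pair $(c,\tau)$. Here $c\in W\cap C$, and $\tau:\Omega\to\Sigma_n$ depends on finitely many coordinates, all at levels $\geq n$ and none of the form $(r,n)$ with $r\in R\smallsetminus\Rd_i(c)$.

Let $\nu_\varphi$ be the distribution of $\Phi(w)\rest W$ when $\Phi$ is computed from $T$ and $K'$, with the pairs $\varphi(n)$ treated as additional instructions. For Borel $E\subseteq\Xwf_W$ let $\|E\|=\sup_\varphi\nu_\varphi(E)$.
\end{definition}

As $I$ is countable in $M$, the fillings form a Polish space, and $\varphi\mapsto\nu_\varphi(E)$ is Borel. So the statement $\|E\|\leq\varepsilon$ is $\mathbf{\Pi}^1_1$, and it is absolute between $M[K']$ and larger models.

\begin{lemma}\label{LemAverage}
For $K'=K^{i+1}$ and Borel $E\subseteq\Xwf_W$ we have $P(x\rest W\in E)\leq\|E\|$.
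\end{lemma}

\begin{proof}
Condition on all coordinates $(r,n)$ such that $r\in R\smallsetminus W$ and $n$ is a hole of $K^{i+1}$. These are not coordinates of $\Xwf_W$, and no instruction of $K^{i+1}$ depends on them. Consider an instruction of $K$ that sits in a hole $n$ of $K^{i+1}$ and has its owner in $W$. Since $W$ is settled, the owner is a cover $c$. After the conditioning, the function of this instruction depends on $(r,n)$ with $r\in R$ only if $r\in\Rd(c)\cap W\subseteq\Rd_i(c)$. So these instructions form a filling $\varphi$, and the conditional distribution of $x\rest W$ is $\nu_\varphi$.
\end{proof}

A subset of $\Xwf_W$ is \emph{simple} if it is a finite Boolean combination of sets that prescribe the value of one coordinate. A function is \emph{simple} if it has finite range and simple fibers.

\begin{mainlemma}\label{MainLemma}
Let $z:\Xwf_W\to\omega$ be a Borel function coded in $M$, and let $\varepsilon>0$. Then $\Kor^+$ forces over $M$ that $\|\{z\neq f\}\|\leq\varepsilon$ for some simple function $f$.
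\end{mainlemma}

\begin{proof}
Work in $M$. Call a Borel set $E$ \emph{approximable} if $\Kor^+$ forces that for every $\eta>0$ there is a simple $F$ with $\|E\triangle F\|\leq\eta$. For $m<\omega$ and $u\in\prod_{v\in W,\,n<m}Z_{v,n}$, let $E^u$ be the set of points that land in $E$ when their levels below $m$ are overwritten by $u$. Let $\Gamma$ be the family of Borel sets $E$ such that $E^u$ is approximable for all $m\geq0$ and all $u$. This is an algebra. It contains the simple sets and is closed under the maps $E\mapsto E^u$.

\begin{claim}\label{ClaimUnion}
If $\langle E_l:l<\omega\rangle$ is an increasing sequence in $\Gamma$ with union $E$, then $\Kor^+$ forces $\|E\smallsetminus E_l\|\to0$.
\end{claim}

\begin{proof}
Fix $k\in\Kor^+$ and put $m=|k|$. Call a condition $k'\leq k$ \emph{solid} if it has no holes at levels $\geq m$. We first prove the following.
\begin{itemize}
\item[$(\dagger)$] Assume that the sets $E_l$ do not depend on the levels below $m$. Then for every solid $k_0$ and every $\varepsilon'>0$, there are $l$ and a solid $k_1\leq k_0$ forcing $\|E\smallsetminus E_l\|\leq\varepsilon'$.
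\end{itemize}
Let $\gamma$ be the supremum of all $\delta$ such that, for some $l$, some solid $k_1\leq k_0$ forces ``$\nu_\varphi(E_l)\geq\delta$ for all fillings $\varphi$''. Choose such $k_1$ and $l$ for $\delta=\gamma-\varepsilon'$. It is enough to show that $k_1$ forces $\nu_\varphi(E_{l'})\leq\gamma$ for all $l'$ and $\varphi$.

If not, there are a generic $K'\supseteq k_1$, a filling $\varphi$ of $K'$, an index $l'$ and a rational $\eta>0$ with $\nu_\varphi(E_{l'})>\gamma+3\eta$. Choose a simple $F$ with $\|E_{l'}\triangle F\|\leq\eta$, so that $\nu_\varphi(F)>\gamma+2\eta$. Choose $n\geq|k_1|$ such that $F$ depends only on levels below $n$. Let $k_2\subseteq K'$ be a condition that forces $\|E_{l'}\triangle F\|\leq\eta$. Take it so long that $|k_2|\geq n$ and the functions in $\varphi\rest n$ depend only on levels below $|k_2|$.

We turn $k_2$ into a solid condition $k_3\leq k_1$. Each hole $n'\in[m,n)$ at which $\varphi(n')=(c,\tau)$ is defined becomes the instruction $(i,c,\tau,|k_2|-1)$. Every other hole at a level $\geq m$ becomes idle with label $i$. The new instructions satisfy (S1) and (S2), and $(k_3)^i=(k_2)^i$. So $k_3\in\Kor^+$.

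Let $K''\supseteq k_3$ be generic and let $\psi$ be a filling of $K''$. We estimate $\nu_\psi(E_{l'})$. Since $E_{l'}$ ignores the levels below $m$, we may assume $\psi\rest m=\varphi\rest m$. Then both measures use the same functions below level $n$, so $\nu_\psi(F)=\nu_\varphi(F)$. Splicing $k_2$ into $K''$ gives a generic schedule that extends $k_2$. The function $\psi\cup\varphi\rest n$ is a filling of that schedule, and its measure is $\nu_\psi$. Hence $\nu_\psi(E_{l'}\triangle F)\leq\eta$, and so $\nu_\psi(E_{l'})>\gamma+\eta$. As $K''$ and $\psi$ were arbitrary, $k_3$ contradicts the definition of $\gamma$. This proves $(\dagger)$.

Now consider a general sequence. There is a finite set $Y$ that contains the restriction of $\Phi(w)\rest W$ to the levels below $m$, for every $w\in\Omega_T$ and every filling of every generic extension of $k$. Indeed, only finitely many variables are awake below $m$, sources and covers have finite alphabets, and the functions for guessers below $m$ are fixed by $k$. So $k$ forces
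\[\|E\smallsetminus E_l\|\leq\sum_{u\in Y}\|E^u\smallsetminus E_l^u\|.\]
Apply $(\dagger)$ to the sequences $\langle E_l^u:l<\omega\rangle$ for $u\in Y$, one after the other, starting from $k$. We get an $l$ and an extension of $k$ forcing that the sum is at most $|Y|\varepsilon'$. Since $k$ and $\varepsilon'$ were arbitrary, the claim follows.
\end{proof}

Applying the claim to the sequences $\langle E_l^u:l<\omega\rangle$, we see that $\Gamma$ is closed under increasing countable unions. So $\Gamma$ contains all Borel sets. By the claim again, it is forced that $\|\{z>l\}\|\leq\varepsilon/2$ for some $l$. It remains to approximate the finitely many sets $\{z=j\}$, $j\leq l$, by simple sets with total error at most $\varepsilon/2$.
\end{proof}

\begin{corollary}\label{CorBound}
For every Borel $z:\Xwf_W\to\omega^\omega$ coded in $M$, there is $g\in M[K^{i+1}]$ such that almost surely $z(x\rest W)\leq^*g$.
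\end{corollary}

\begin{proof}
In $M[K^{i+1}]$ choose simple functions $f_n$ with $\|\{z(\cdot)(n)\neq f_n\}\|\leq2^{-n}$, and let $g(n)=\max f_n$. Apply Lemma~\ref{LemAverage} and the Borel--Cantelli lemma.
\end{proof}

\subsection{Catching}

\begin{lemma}\label{LemCatch}
In Context~\ref{CtxStage}, let $z:\Xwf_W\to\omega^\omega$ be Borel and coded in $M$, and let $v\notin W$. Assume one of the following.
\begin{enumerate}[(a)]
\item $v\in C$, $W\cap R\subseteq\Rd_i(v)$, and $z$ takes values in $\prod_nG_n$.
\item $v\in A$, $\st(v)=i$, and $\Rd(v)$ includes $W\cap S$, all $\Rd_i(c)$ with $c\in W\cap C$, and all $\Rd(a)$ with $a\in W\cap A$.
\end{enumerate}
Then almost surely $x(v)$ catches $z(x\rest W)$.
\end{lemma}

\begin{proof}
It suffices to find, for each rational $\varepsilon>0$, arbitrarily large $n$ such that $z(x\rest W)(n)\in x(v,n)$ with probability at least $1-\varepsilon$. We use a density argument in $\Kor/K^i$ over $M$. Let $k\in\Kor/K^i$.

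There are infinitely many holes $n$ of $K^i$ at which at most $n$ variables are awake. To see this, extend a given condition of $\Tor\times\Kor^i$ by a long run of holes, and raise its number $m$ without adding stems. Choose such an $n\geq|k|,|T(v)|$, as large as we wish. The points of $\Omega_T$ have at most $h_n$ different restrictions to the levels below $n$. Let $Y$ be the set of these restrictions.

Extend $k$ to $k_0\in\Kor/K^i$ of length $n+1$ by copying $K^i$. By Main Lemma~\ref{MainLemma}, there are a simple $f$ and a condition $k_1\leq(k_0)^{i+1}$ in $\Kor^+$ forcing $\|\{z(\cdot)(n)\neq f\}\|\leq\varepsilon$. We may assume that $f$ depends only on levels below $|k_1|$ and, in case (a), that $f$ takes values in $G_n$.

We define $k_2\leq k$ of length $|k_1|$. Below $n$ it agrees with $k_0$. Above $n$ it agrees with $k_1$, except that all holes become idle with label $i$. At level $n$ it will have an instruction $(i,v,\tau,|k_1|-1)$. Since $v\notin W$, the function $F(w)=f(\Phi(w)\rest W)$ is already determined by $T$ and the other entries of $k_2$. It depends on finitely many coordinates, all below level $|k_1|$. Let $w[u]$ be $w$ with its levels below $n$ overwritten by $u$, and put
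\[\tau(w)=\{F(w[u]):u\in Y\}\in Z_{v,n}.\]

Requirement (S1) is clear. For the other two, fix $u$ and consider the value of $\Phi(w[u])$ at a cover or guesser from $W$. At levels $\leq n$ this value is constant, because the instructions below $n$ depend only on levels below $n$. At a level $>n$ it is constant or is given by an instruction of $k_1$, which depends only on levels $>n$. So $\tau$ depends on $(r,n)$ only if $r\in W$, and (S2) holds in case (a). In case (b), $\tau$ is a function of
\begin{itemize}
\item coordinates of sources in $W$, which belong to $\Rd(v)$,
\item cover functions with owners $c\in W$ and labels $\leq i$, which are safe for all $r\notin\Rd_i(c)$ and hence for all $r\notin\Rd(v)$, and
\item functions owned by guessers $a\in W$, which satisfy (S3) with $\Rd(a)\subseteq\Rd(v)$.
\end{itemize}
So (S3) holds, and $k_2\in\Kor/K^i$.

Suppose that $K$ extends $k_2$. Splicing $k_1$ into $K^{i+1}$ gives a $\Kor^+$-generic $K'\supseteq k_1$. Every filling of $K^{i+1}$ is a filling of $K'$ and, as $v\notin W$, it gives the same measure on $\Xwf_W$ in both roles. So $\|\{z(\cdot)(n)\neq f\}\|\leq\varepsilon$ holds for $K^{i+1}$ as well. By Lemma~\ref{LemAverage}, $z(x\rest W)(n)=f(x\rest W)$ with probability at least $1-\varepsilon$. Finally, $f(x\rest W)=F(w)\in\tau(w)=x(v,n)$ for all $w\in\Omega_T$.
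\end{proof}

\subsection{Back to $\Por$}
From now on $(x,\langle g_b:b\in B\rangle)$ denotes the generic point added by $\Por$.

\begin{theorem}\label{ThmSummary}
For every $\Por$-name $\dot z$ for a member of $\omega^\omega$ there are a countable $W\subseteq I$, its \emph{support}, and $b\in B$, its \emph{bound}, such that $\Por$ forces the following.
\begin{enumerate}[(1)]
\item $\dot z\leq^*g_{b'}$ if $b'>b$, and $g_{b'}\not\leq^*\dot z$ if $b'\not<b$.
\item If $r\in R\smallsetminus W$ and $r\notin\Rd(v)$ for all $v\in W\cap(C\cup A)$, then $\rnd(x(r))\notin N_{\dot z}$.
\item If $s\in X\smallsetminus W$, then the slalom of width $n+1$ coded by $\dot z$ does not localize $\br(x(s))$.
\item If $s\in X\smallsetminus W$ and $s\notin\Rd(a)$ for all $a\in W\cap A$, then $\br(x(s))$ is not infinitely equal to $\dot z$.
\item If $c\in C\smallsetminus W$, $W\cap R\subseteq\Rd(c)$ and $\dot z\in\prod_nG_n$, then $x(c)$ catches $\dot z$.
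\item If $a\in A$, $\st(a)\geq i(b)$, and $\Rd(a)$ includes $W\cap S$, all $\Rd_{\st(a)}(c)$ with $c\in W\cap C$, and all $\Rd(a')$ with $a'\in W\cap A$, then $x(a)$ catches $\dot z$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Fact~\ref{FactTransfer}, $\dot z$ is given by a Borel function of $x\rest W$ and $\langle g_{b'}:b'\in B_0\rangle$, where $W\subseteq I$ and $B_0\subseteq B$ are countable. Choose $b$ above all members of $B_0$ such that $i(b)=i+1$ and $W$ is settled at $i$. Let $D=\{b':b'<b\}$. For fixed indices, each of (1)--(6) is a Baire property, so it suffices to check that it holds almost surely in every $\Qor$-extension.

There the $g_{b'}$ are constants. Substituting them gives a Borel function $z$ on $\Xwf_W$. It is coded in the model $M$ of Context~\ref{CtxStage}, for this $D$ and for $i$ or any larger stage. For $i$ itself, $M[K^{i+1}]=M_b$, so (1) follows from Corollary~\ref{CorBound} and Fact~\ref{FactHechler}(c). Lemma~\ref{LemRandom} gives (2), and Lemma~\ref{LemEvade} gives (3) and (4). For (5), truncate $z$ so that it takes values in $\prod_nG_n$, and use Lemma~\ref{LemCatch}(a) at a stage $i'\geq i$ with $W\cap R\subseteq\Rd_{i'}(c)$. For (6), use Lemma~\ref{LemCatch}(b) at stage $\st(a)$. Note that $a\notin W$, because $W$ is settled at that stage.
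\end{proof}

\section{Proof of the main result}\label{SecMain}

\begin{maintheorem}\label{MainThm}
Let $\kb,\kcm\leq\theta\leq\kd<\kcn$ be uncountable regular cardinals, and let $\mu>\kcn$ be a cardinal of cofinality $\theta$. Let $\mu\leq\knm\leq\knn\leq\kct$ be cardinals such that
\begin{enumerate}[(i)]
\item $\cof([\alpha]^{<\kcn})\leq\knm$ for all $\alpha<\mu$, and $\cof([\mu]^{<\kcn})=\knn$,
\item $\cof([\knm]^{<\kcm})=\knm$ and $\kct^{\aleph_0}=\kct$.
\end{enumerate}
Then some ccc poset forces $\add(\Nwf)=\aleph_1$, $\cof(\Nwf)=\cfrak=\kct$ and
\[\bfrak=\kb,\quad\cov(\Mwf)=\kcm,\quad\dfrak=\kd,\quad\cov(\Nwf)=\kcn,\quad\non(\Mwf)=\knm,\quad\non(\Nwf)=\knn.\]
\end{maintheorem}

\begin{proof}
Let $\langle\mu_i:i<\theta\rangle$ be increasing and cofinal in $\mu$. We specify the data of Context~\ref{Frame}, taking the four sets of variables to be disjoint.
\begin{itemize}
\item $R$ is a cofinal subset of $[\mu]^{<\kcn}$ of size $\knn$ that contains all singletons. For $y\in[\mu]^{<\kcn}$ let $R(y)=\{r\in R:y\not\subseteq r\}$. This set increases with $y$.
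\item $X$ is a set of size $\kct$. Fix $X_0\subseteq X$ of size $\knm$ and a cofinal $\mathcal{Y}\subseteq[X_0]^{<\kcm}$ of size $\knm$.
\item $C=\{c_{y,\alpha}:y\in R,\ \alpha<\knn\}$, with $\Rd_i(c_{y,\alpha})=R(y\cap\mu_i)$. So $\Rd(c_{y,\alpha})=R(y)$.
\item For $i<\theta$ fix a cofinal $R_i\subseteq[\mu_i]^{<\kcn}$ of size at most $\knm$. The guessers are the triples $a=(i,y,Y)$ with $i<\theta$, $y\in R_i$ and $Y\in\mathcal{Y}$. We put $\st(a)=i$ and $\Rd(a)=R(y)\cup Y\cup(X\smallsetminus X_0)$. So $|A|=\knm$.
\end{itemize}
For a cover or guesser $v$, let $y(v)$ be its parameter $y$. For $r\in R$, let $y(r)=\{\xi\}$ for some $\xi\in\mu\smallsetminus r$, so that $r\in R(y(r))$.

Let $\Por$ be the poset of Definition~\ref{DefP}. It is ccc by Lemma~\ref{LemCcc}. We compute the cardinals in the extension, using (1)--(6) of Theorem~\ref{ThmSummary}. When several names are given, $W^*$ denotes the union of their supports.

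\smallskip
\emph{The values of $\bfrak$ and $\dfrak$.} Fewer than $\kb$ members of $B$ have a strict upper bound, and $|B|=\kd$. So (1) gives $\bfrak\geq\kb$ and $\dfrak\leq\kd$. A real with bound $(\beta,\delta,i)$ does not dominate $g_{(\beta,0,0)}$, so $\bfrak\leq\kb$. Nor does it dominate $g_{(0,\delta',0)}$ for any $\delta'\geq\delta$, so $\dfrak\geq\kd$.

\smallskip
\emph{$\cov(\Nwf)\geq\kcn$ and $\non(\Nwf)\leq\knn$.} Given fewer than $\kcn$ names $\dot z$, choose $r\in R$ that includes $y(v)$ for all $v\in W^*\smallsetminus X$. Then $r\notin R(y(v))$ for these $v$. So $r\notin W^*$, and $r\notin\Rd(v)$ for all covers and guessers $v\in W^*$. By (2), $\rnd(x(r))$ avoids all the given sets $N_{\dot z}$. Both inequalities follow, since $|R|=\knn$.

\smallskip
\emph{$\cov(\Nwf)\leq\kcn$ and $\non(\Nwf)\geq\knn$.} These cardinals can be computed in $\prod_nG_n$ with the uniform product measure. As $h_n/G_n=2^{-n}$, the points caught by a given $x(c)$ form a null set. For a single name with support $W$, choose $\xi<\kcn$ outside $\bigcup(W\cap R)$, and $\alpha<\omega_1$ with $c_{\{\xi\},\alpha}\notin W$. By (5), this cover catches the real. So $\kcn$ null sets cover the space.

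Given fewer than $\knn$ names, $W^*\cap R$ is not cofinal in $[\mu]^{<\kcn}$. So there is $y\in R$ with $W^*\cap R\subseteq R(y)$. Choose $\alpha<\knn$ with $c_{y,\alpha}\notin W^*$. By (5), this cover catches all the given reals, and so they form a null set.

\smallskip
\emph{$\cov(\Mwf)\geq\kcm$ and $\non(\Mwf)\leq\knm$.} Let fewer than $\kcm$ names be given, so $|W^*|<\kcm\leq\theta$. Choose $i<\theta$ above the last coordinates of their bounds, and so large that $y(v)\subseteq\mu_i$ for all $v\in W^*\cap(R\cup A)$. Choose $y\in R_i$ that includes $y(v)\cap\mu_i$ for all $v\in W^*\smallsetminus X$. Choose $Y\in\mathcal{Y}$ that includes $W^*\cap X_0$ and the third components of all guessers in $W^*$. Then $a=(i,y,Y)$ satisfies the hypothesis of (6) for each of the names, so $x(a)$ catches all the given reals. Since $|A|=\knm$, both inequalities follow from Fact~\ref{FactChar}(a) and Remark~\ref{RemCatch}.

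\smallskip
\emph{$\cov(\Mwf)\leq\kcm$ and $\non(\Mwf)\geq\knm$.} By (4), a given real is infinitely equal to $\br(x(s))$ for fewer than $\kcm$ many $s\in X_0$. As $|X_0|=\knm>\kcm$, both inequalities follow from Fact~\ref{FactChar}(a).

\smallskip
\emph{The remaining entries.} By (3), a slalom of width $n+1$ localizes $\br(x(s))$ for only countably many $s\in X$. So $\add(\Nwf)=\aleph_1$ and $\cof(\Nwf)\geq\kct$. Finally, there are only $\kct^{\aleph_0}=\kct$ Baire functions in $V$, so $\cfrak\leq\kct$ by Fact~\ref{FactTransfer}.
\end{proof}

\begin{remark}\label{RemStrongLimit}
If $\mu$ is a strong limit cardinal, then (i) just says $\knn=2^\mu$. Indeed, $2^\mu=\mu^\theta\leq\cof([\mu]^{<\kcn})\cdot2^{\kcn}$ and $2^{\kcn}<\mu$. Since $\kcm\leq\cf(\mu)$, the first half of (ii) then holds for $\knm=\mu$ and for $\knm=\mu^+$.
\end{remark}

\begin{corollary}\label{CorMain}
Consider the chain
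\[\aleph_1=\add(\Nwf)<\bfrak<\cov(\Mwf)<\dfrak<\cov(\Nwf)<\non(\Mwf)<\non(\Nwf)<\cof(\Nwf)=\cfrak\]
and the chain obtained from it by exchanging $\bfrak$ and $\cov(\Mwf)$.
\begin{enumerate}[(a)]
\item Each of them is consistent relative to ZFC, and the dual of each is refutable.
\item With all values regular, each of them implies that there is an inner model with a measurable cardinal, and is consistent relative to a supercompact cardinal.
\item $(*)$ is consistent with $\non(\Mwf)=\aleph_{\omega_1}$ and $\cfrak=\aleph_{\omega_1+1}$, and these values are the least possible.
\end{enumerate}
\end{corollary}

\begin{proof}
The ZFC statements are Theorem~\ref{ThmZFC}(a) and Corollary~\ref{CorZFC}. For the models in (a) and (b), let $\{\kb,\kcm\}=\{\aleph_2,\aleph_3\}$, $\theta=\kd=\aleph_4$ and $\kcn=\aleph_5$. For (a), assume GCH and take $\knm=\mu=\aleph_{\omega_4}$, $\knn=\mu^+$ and $\kct=\mu^{++}$. For (b), start from a strong limit cardinal $\mu$ of cofinality $\aleph_4$ with $2^\mu=\mu^{++}$. Such a cardinal is obtained by Magidor forcing \cite{Ma} at a supercompact $\mu$ with $2^\mu=\mu^{++}$. Take $\knm=\mu^+$, $\knn=\mu^{++}$ and $\kct=\mu^{+++}$. For (c), assume GCH and take $\kb=\kcm=\theta=\kd=\aleph_1$, $\kcn=\aleph_2$, $\knm=\mu=\aleph_{\omega_1}$ and $\knn=\kct=\mu^+$.
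\end{proof}

The last two corollaries show that the restrictions of Section~\ref{SecZFC} are sharp.

\begin{corollary}\label{CorGCH}
Assume GCH. Let $\kcm\leq\kb\leq\kd<\kcn$ be uncountable regular cardinals, and let $\knm$ and $\knn$ be cardinals with $\kcn\leq\knm<\knn$. Some ccc poset forces these six cardinals to be the values of $\cov(\Mwf)$, $\bfrak$, $\dfrak$, $\cov(\Nwf)$, $\non(\Mwf)$ and $\non(\Nwf)$ if and only if $\kb\leq\cf(\knm)\leq\kd$ and $\knn=\knm^+$.
\end{corollary}

\begin{proof}
Use Corollary~\ref{CorZFC}(c) in one direction, and Main Theorem~\ref{MainThm} with $\mu=\knm$ in the other.
\end{proof}

\begin{corollary}\label{CorCriterion}
For an infinite cardinal $\lambda=\lambda^{\aleph_0}$, the following are equivalent.
\begin{enumerate}[(a)]
\item Some ccc poset forces $(*)$ together with $\non(\Mwf)=\lambda$.
\item $\cof([\lambda]^{\leq\chi})>\lambda$ for some infinite cardinal $\chi<\lambda$.
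\end{enumerate}
\end{corollary}

\begin{proof}
A cofinal subset of $[\lambda]^{\leq\chi}$ stays cofinal in ccc extensions, so (a) implies (b) by Corollary~\ref{CorZFC}(a). Assume (b), and let $\mu\leq\lambda$ be the least cardinal with $\cof([\mu]^{\leq\chi})>\lambda$. Clearly $\mu>\chi$. By minimality, $\cof([\mu]^{\leq\chi})$ would be at most $\mu\cdot\lambda$ if $\cf(\mu)>\chi$, and at most $\lambda^{\aleph_0}$ if $\cf(\mu)=\omega$. So $\omega<\cf(\mu)\leq\chi$, and hence $\mu>\chi^+$. Apply Main Theorem~\ref{MainThm} with $\kb=\kcm=\aleph_1$, $\theta=\kd=\cf(\mu)$, $\kcn=\chi^+$, $\knm=\lambda$, $\knn=\cof([\mu]^{\leq\chi})$ and $\kct=\knn^{\aleph_0}$.
\end{proof}

\section{Questions}\label{SecQ}

\begin{question}
Are the two chains of Corollary~\ref{CorMain} consistent with $\aleph_1<\add(\Nwf)$ and $\cof(\Nwf)<\cfrak$ in place of the two equalities?
\end{question}

The natural attempt is to use localization forcing in the definition of $\Qor$. But the proof of Lemma~\ref{LemCcc} needs a common extension of $l$ conditions, where $l$ is known only after their stems are fixed. Localization forcing does not provide this.

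\begin{question}
What is the exact consistency strength of $(*)$ with $\non(\Mwf)$ regular? Is it that of a failure of the singular cardinal hypothesis at uncountable cofinality?
\end{question}

\begin{question}
Over a model of GCH, can a ccc poset force $(*)$ with $\cf(\non(\Mwf))<\cov(\Mwf)$?
\end{question}

This is the case that has to be settled in order to drop the assumption $\kcm\leq\kb$ from Corollary~\ref{CorGCH}.

\end{document}
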